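\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title{Rational Approximation with Square Denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We improve Zaharescu's exponent $4/7$ in Heilbronn's problem on small values of $\alpha n^2$ modulo one. Using the recent zero-free half-plane for Dirichlet $L$-functions, we show that for all real $\alpha$ and all $N$ there is $1\le n\le N$ with $\|\alpha n^2\|\le N^{-2/3+o(1)}$. Independently of any information about zeros, we obtain the exponent $26/45$. The latter rests on a new bound for the least integer with prescribed Legendre symbols: for every modulus $q$, each coset of the squares in $(\Z/q\Z)^\times$ contains a positive integer $O(q^{3/13+\ve})$.
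\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Write $\|x\|$ for the distance from $x\in\R$ to the nearest integer. By Dirichlet's theorem, for every real $\alpha$ and every $N\ge1$ there is a positive integer $n\le N$ with $\|\alpha n\|\le 1/N$. Hardy and Littlewood \cite{HL} asked what happens when the denominators are required to be squares. Let us say that $\theta>0$ is an \emph{admissible exponent} if for every $\ve>0$
\begin{equation}\label{eq:adm}
\min_{1\le n\le N}\|\alpha n^2\|\ll_\ve N^{-\theta+\ve}\qquad\text{for all }\alpha\in\R,\ N\ge1,
\end{equation}
with an implied constant that does not depend on $\alpha$. No $\theta>1$ is admissible, as one sees by taking $\alpha=1/p$ and $N=p-1$ with $p$ prime. The conjecture that $\theta=1$ is admissible is known as Heilbronn's problem; see \cite{Baker} for its history and its many relatives. The main results on it are the following.
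\begin{itemize}
\item Heilbronn \cite{H}, improving on Vinogradov, showed in 1948 that $1/2$ is admissible.
\item Friedlander and Iwaniec \cite{FI} went beyond $1/2$ assuming a conjecture on incomplete Kloosterman sums.
\item Zaharescu \cite{Z} showed in 1995 that $4/7$ is admissible.
\item In the same paper he proved that, for $\theta<2/3$, the inequality $\|\alpha n^2\|<n^{-\theta}$ has infinitely many solutions. His method gives the uniform statement \eqref{eq:adm} with exponent $2/3$ under the Generalized Riemann Hypothesis (GRH).
\end{itemize}
To our knowledge $4/7$ is still the best unconditional exponent in the literature. In this paper we improve it in two ways, and in particular we remove GRH from the uniform exponent $2/3$. We do not reach the conjectured exponent $1$.

\subsection{Statement of results}
Our first theorem says that $2/3$ is admissible, with an explicit form of the factor $N^\ve$.

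\begin{Thm}\label{main}
There is an absolute constant $C$ such that for every $\alpha\in\R$ and every $N\ge16$,
$$\min_{1\le n\le N}\|\alpha n^2\|\le N^{-2/3}\exp\left(\frac{C\log N}{\log\log N}\right).$$
\end{Thm}

The proof is short. It combines Zaharescu's lattice argument with one deep result, the quasi-Riemann hypothesis \cite{O}, which we quote as Theorem \ref{qrh}. That result is at present a preprint, accompanied by a Lean formalization. Most of our work goes into the next theorem, which does not depend on it.

\begin{Thm}\label{classical}
The exponent $26/45$ is admissible. This follows from the character sum estimates of Weil and Burgess and the large sieve, without any information about zeros of $L$-functions.
\end{Thm}

For comparison, $4/7=0.5714\ldots$ and $26/45=0.5777\ldots$.

Both theorems depend on the size of the same quantity. For $q\ge1$ let $G_q$ be the quotient of $(\Z/q\Z)^\times$ by its subgroup of squares, and call the elements of $G_q$ \emph{classes}. Put
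$$\nu(q):=\min\{R\ge1:\text{every class in }G_q\text{ contains a positive integer}\le R\}.$$
For odd $q$ this measures how far one must go to see every pattern of Legendre symbols at the primes dividing $q$. Estimating it is Problem 1 of Hanson, Vaughan and Zhang \cite{HVZ}, who obtained strong bounds for many moduli. Soundararajan and Vargas \cite{SV} have recently studied the trivial class.

Burgess's estimate gives $\nu(q)\ll_\ve q^{1/4+\ve}$ for all $q$. When $q$ is prime, $\nu(q)$ is the least quadratic nonresidue, and Vinogradov's multiplicative trick lowers $1/4$ to $1/(4\sqrt e)$ \cite{Bu1}. That trick produces an integer \emph{outside a given subgroup}. For composite $q$ one needs an integer \emph{inside a given coset}, and the number of cosets is unbounded. We show that one can nevertheless go below $1/4$.

\begin{Thm}\label{cosets}
For every $\ve>0$ and every $q\ge1$ one has $\nu(q)\ll_\ve q^{3/13+\ve}$. The proof uses only the estimates of Weil and Burgess.
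\end{Thm}

A saving over $1/4$ for a related question, on simultaneous power nonresidues modulo a single prime, was obtained by Ford, Garaev and Konyagin \cite{FGK}.

The link between $\nu$ and Heilbronn's problem is as follows. Let $b/d$ be close to $\alpha$, and let $r$ be a small integer in the class of $b$ modulo $d$. Then the cone
$$\{(n,t)\in\Z^2: bn^2\equiv rt^2\pmod d\}$$
contains a lattice of index $d$. After a diagonal change of scale, a short vector of this lattice gives a small value of $\|\alpha n^2\|$. The outcome can be stated as a transference theorem.

\begin{Thm}\label{transfer}
Let $0\le\kappa\le1$, and suppose that $\nu(q)\ll_\ve q^{\kappa+\ve}$ for every $\ve>0$. Then the exponent $2/(3+2\kappa)$ is admissible.
\end{Thm}

The case $\kappa=1/4$ is Zaharescu's $4/7$, and the idea behind Theorem \ref{transfer} is his \cite{Z}. We give a complete proof because we need the statement with $\kappa$ as a parameter.

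\subsection{Outline of the paper}
In \S\ref{lattices} we pass from short vectors to square denominators and prove Theorem \ref{transfer}. In \S\ref{sums} we prepare three estimates for real characters. The main results are proved in \S\ref{proofs}: Theorem \ref{main} in \S\ref{pf main}, and Theorems \ref{cosets} and \ref{classical} in \S\ref{pf cosets}, which contains the main new argument. In \S\ref{further} we describe the limits of the method.

\section{Short vectors and square denominators}\label{lattices}

Throughout, $\tau$ is the divisor function and $\varphi$ is Euler's function. We use freely that $\tau(q)=q^{o(1)}$ and $\varphi(q)/q\gg1/\log\log q$ as $q\to\infty$, and that $|G_q|\le2\tau(q)$ and $\nu(q)\le q$.

We begin with Zaharescu's lattice argument.

\begin{Lemma}\label{mink}
Let $\alpha\in\R$, let $b,d$ be coprime integers with $d\ge1$, and let $M>1$. Then there is an integer $1\le n\le M$ with
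$$\|\alpha n^2\|\le\frac{d\,\nu(d)}{M^2}+\frac{M^2|d\alpha-b|}{d}.$$
\end{Lemma}

\begin{proof}
Choose $1\le r\le\nu(d)$ in the class of $b$, and an integer $c$ with $b\equiv rc^2\pmod d$. The lattice $\{(n,t)\in\Z^2:t\equiv cn\pmod d\}$ has covolume $d$. By Minkowski's theorem it contains a nonzero vector with $0\le n\le M$ and $|t|\le d/M$. If $n=0$, then $d\mid t$ and $|t|<d$, so the vector is zero. Hence $n\ge1$. Now write
$$\alpha n^2=\frac{bn^2-rt^2}{d}+\frac{rt^2}{d}+\frac{(d\alpha-b)n^2}{d},$$
and note that the first term on the right is an integer.
\end{proof}

Taking $M^2=2d\nu(d)/\delta$, we obtain

\begin{Cor}\label{dict}
Let $\alpha,b,d$ be as above and $0<\delta\le1$. If $4\nu(d)|d\alpha-b|\le\delta^2$, then $\|\alpha n^2\|\le\delta$ for some $n\ge1$ with $n^2\le2d\nu(d)/\delta$.
\end{Cor}

The characters of $G_q$ are the real Dirichlet characters modulo $q$. For a Dirichlet character $\chi$, let $\chi^*$ be the primitive character inducing it, and put
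$$S(\chi,x):=\max_{y\le x}\Big|\sum_{1\le n\le y}\chi(n)\Big|.$$
If $\chi$ is primitive and nonprincipal, then $S(\chi,x)$ is at most its conductor.

\begin{Lemma}\label{count}
Let $\mathcal H$ be a group of real characters modulo $q$, let $x,B\ge1$, and suppose that $S(\chi^*,x)\le B$ for all nonprincipal $\chi\in\mathcal H$. Then for every $g\in G_q$,
$$\Big|\#\{n\le x:(n,q)=1,\ \chi(n)=\chi(g)\text{ for all }\chi\in\mathcal H\}-\frac{\varphi(q)}{q}\frac{x}{|\mathcal H|}\Big|\le\tau(q)B.$$
\end{Lemma}

\begin{proof}
For every $\chi$ modulo $q$ we have
$$\sum_{n\le x}\chi(n)=\sum_{f\mid q}\mu(f)\chi^*(f)\sum_{m\le x/f}\chi^*(m).$$
For principal $\chi$ this is within $\tau(q)$ of $\varphi(q)x/q$. For the other $\chi\in\mathcal H$ it is at most $\tau(q)B$ in absolute value. Apply orthogonality.
\end{proof}

When there is some freedom in the choice of $d$, one can make $\nu(d)$ very small. The argument goes back to Linnik \cite{L}; a similar statement for short intervals is in \cite{HVZ}.

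\begin{Lemma}\label{average}
Let $0<\ve<1$, let $D$ be large in terms of $\ve$, and put $K=D^\ve$. Let $q\ge1$ and $q'\ge0$ be coprime integers with $q'+Kq\le D$. Then $\nu(q'+jq)\le K^2$ for some integer $1\le j\le K$.
\end{Lemma}

\begin{proof}
Put $R=K^2$ and $\eta=\ve/20$. Call a primitive nonprincipal character $\chi$ of conductor at most $D$ \emph{bad} if $S(\chi,R)>R^{1-\eta}$. The conductor of a bad character exceeds $R^{1-\eta}>K$.

If $\chi$ is bad, then $|\sum_{n\le y}\chi(n)|\ge R^{1-\eta}/2$ for one of the at most $4R^\eta$ positive multiples $y\le R$ of $R^{1-\eta}/4$. Let $k=\lceil1/\ve\rceil$, so that $D^2\le R^k\le D^4$. The large sieve \cite[Theorem 7.13]{IK} states that
$$\sum_{\chi}\Big|\sum_{m\le M}a_m\chi(m)\Big|^2\le(D^2+M)\sum_{m\le M}|a_m|^2,$$
where $\chi$ runs over the primitive characters of conductor at most $D$. We apply it to the $k$-th power of $\sum_{n\le y}\chi(n)$, whose coefficients are bounded by the $k$-fold divisor function. This gives
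$$\sum_\chi\Big|\sum_{n\le y}\chi(n)\Big|^{2k}\ll_k R^{2k}(\log D)^{k^2}.$$
So the number of bad characters is
$$\ll_k R^{\eta+2k\eta}(\log D)^{k^2}\le D^{\ve/2}(\log D)^{k^2},$$
which is less than $\lfloor K\rfloor$ for large $D$.

The numbers $q'+jq$ are coprime to $q$. Hence an integer greater than $K$ divides at most one of those with $1\le j\le K$. Therefore one of them, say $d$, is not divisible by the conductor of any bad character. By Lemma \ref{count}, each class in $G_d$ contains at least
$$\frac{\varphi(d)}{d}\frac{R}{|G_d|}-\tau(d)R^{1-\eta}$$
positive integers up to $R$. Since $d\le D$, this is positive when $D$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Fix $0<\ve\le1/100$, let $\delta>0$ be small in terms of $\ve$, and put
$$D=\delta^{-8},\qquad K=D^\ve,\qquad X=8K^3\delta^{-2}.$$
By Dirichlet's theorem there are coprime $a,q$ with $1\le q\le X$ and $\xi:=|q\alpha-a|\le1/X$. We claim that there is $n\ge1$ with
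\begin{equation}\label{eq:claim}
\|\alpha n^2\|\le\delta\qquad\text{and}\qquad n^2\le24K^3\nu(q)\delta^{-3}.
\end{equation}

If $4\nu(q)\xi\le\delta^2$, this follows from Corollary \ref{dict} applied to $a/q$. So assume that $\xi>0$ and
\begin{equation}\label{eq:case2}
1/\xi<4\nu(q)\delta^{-2}.
\end{equation}
Choose integers $a',q'$ with $qa'-q'a=\pm1$. After adding a multiple of $(a,q)$ to $(a',q')$ and changing signs if necessary, we may assume that $|q'\alpha-a'|\le\xi$ and $q'\ge0$. Since
$$q(q'\alpha-a')-q'(q\alpha-a)=\mp1$$
and $q\xi\le1$, we have $q'\le2/\xi$. Thus, by \eqref{eq:case2},
$$q'+Kq\le3K/\xi\le12K\nu(q)\delta^{-2}\le12KX\delta^{-2}\le D.$$
Lemma \ref{average} provides $1\le j\le K$ such that $d=q'+jq$ satisfies $\nu(d)\le K^2$. The integer $b=a'+ja$ is coprime to $d$, and $|d\alpha-b|\le2K/X$. Hence
$$4\nu(d)|d\alpha-b|\le8K^3/X=\delta^2.$$
Corollary \ref{dict} and the bound $d\le12K\nu(q)\delta^{-2}$ now give \eqref{eq:claim}.

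Finally $K^3=\delta^{-24\ve}$ and $\nu(q)\ll_\ve X^{\kappa+\ve}\ll\delta^{-2\kappa-27\ve}$. So the integer in \eqref{eq:claim} satisfies $n\ll_\ve\delta^{-3/2-\kappa-26\ve}$, uniformly in $\alpha$. Since $\ve$ is arbitrary, the theorem follows.
\end{proof}

\section{Character sums}\label{sums}

A real primitive character is the product of a function of period $8$ and a Jacobi symbol $\leg{\cdot}{m}$, where $m$ is the odd part of the conductor and is squarefree.

Burgess's theorem \cite{Bu2} (see also \cite[Chapter 12]{IK}) states that, for $m>1$ and every integer $r\ge1$, the sum of $\leg{n}{m}$ over an interval of length $x\ge 1$ is
$$\ll_{r,\ve}x^{1-1/r}m^{(r+1)/(4r^2)+\ve}.$$
Splitting into progressions modulo $8$ and taking $r$ large gives the form that we need.

\begin{Thm}[Burgess]\label{burgess}
For every $\ve>0$ there is $\eta>0$ such that $S(\chi,x)\ll_\ve xQ^{-\eta}$ whenever $\chi$ is a real primitive nonprincipal character of conductor at most $Q$ and $x\ge Q^{1/4+\ve}$.
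\end{Thm}

If the conductor has no large prime factor, shorter sums can be treated by the differencing method of Heath-Brown \cite{HB} and Graham--Ringrose \cite{GR}. We include the proof, since we need to go down to lengths just above the bound for the prime factors.

\begin{Lemma}\label{smooth}
For every $\ve>0$ there is $\eta>0$ with the following property. Let $W\ge8$, and let $\chi$ be a real primitive nonprincipal character whose conductor is at most $W^{13}$ and has no prime factor greater than $W$. Then $S(\chi,x)\ll_\ve xW^{-\eta}$ for all $x\ge W^{1+\ve}$.
\end{Lemma}

\begin{proof}
We may assume that $\ve\le1/104$. If the conductor is at most $8W$ there is nothing to prove, so suppose that its odd part $m$ exceeds $W$.

Start with the prime factorization of $m$, and multiply together two factors not exceeding $W^{1/2}$ for as long as this is possible. In the end all factors are at most $W$, and all but at most one exceed $W^{1/2}$. Adjoining the factor of period $8$, we can write
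$$\chi=\leg{\cdot}{m_0}\chi_1\cdots\chi_k,\qquad W^{1/2}<m_0\le W,\qquad k\le26.$$
Here $\chi_i$ is real, is bounded by $1$, and has a period $m_i\le W$ coprime to $m_0$.

Put $H=\lfloor W^\ve\rfloor$, so that $Hm_i\le x$. Let $I$ be an interval of length at most $x$, and let $f,g$ be real functions bounded by $1$, where $g$ has period $m_i$. Extend $f$ by zero outside $I$. Then
$$H\sum_nf(n)g(n)=\sum_ng(n)\sum_{h=1}^Hf(n+hm_i),$$
and the Cauchy--Schwarz inequality gives
$$\Big|\frac1x\sum_{n\in I}f(n)g(n)\Big|^2\ll\frac1H+\max_{1\le h\le H}\Big|\frac1x\sum_{n,\,n+hm_i\in I}f(n)f(n+hm_i)\Big|.$$
Differencing preserves the periods of the remaining factors. We may therefore remove $\chi_k,\dots,\chi_1$ in turn, and we obtain
\begin{equation}\label{eq:vdc}
\left(\frac{S(\chi,x)}{x}\right)^{2^k}\ll\frac1H+\max_{\mathbf h,\,I}\Big|\frac1x\sum_{n\in I}\leg{P_{\mathbf h}(n)}{m_0}\Big|.
\end{equation}
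The maximum is over intervals $I$ of length at most $x$ and over $\mathbf h\in\{1,\dots,H\}^k$, and
$$P_{\mathbf h}(n)=\prod_{J\subset\{1,\dots,k\}}\Big(n+\sum_{i\in J}h_im_i\Big).$$

Let $p$ be a prime dividing $m_0$ but not $h_1\cdots h_k$. We claim that $P_{\mathbf h}$ has a root of odd multiplicity modulo $p$. If not, then for a primitive $p$-th root of unity $\zeta$ in an algebraic closure of $\mathbb F_2$ we would have
$$\prod_{i=1}^k(1+\zeta^{h_im_i})=\sum_J\zeta^{\sum_{i\in J}h_im_i}=0.$$
This is impossible, because $p\nmid h_im_i$ for each $i$. Weil's bound \cite[Theorem 11.23]{IK} therefore applies, and gives
$$\Big|\sum_{n\bmod p}\leg{P_{\mathbf h}(n)}{p}\Big|\le2^k\sqrt p.$$
For the other primes dividing $m_0$ we use the trivial bound. Since $h_1\cdots h_k\le W^{1/4}\le m_0^{1/2}$, the complete sum modulo $m_0$ is at most $\tau(m_0)^km_0^{3/4}$ in absolute value. Cutting $I$ into complete periods, we bound the right side of \eqref{eq:vdc} by
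$$\ll H^{-1}+\tau(m_0)^km_0^{-1/4}+m_0/x\ll W^{-\ve}.\qedhere$$
\end{proof}

The last estimate is a counting version of Vinogradov's trick. For prime moduli a sharper statement is proved in \cite{BGHS}. The numerical fact behind it is that $2/13>1/(4\sqrt e)$.

\begin{Lemma}\label{signs}
Let $\chi$ be a real nonprincipal character modulo $q$, and let $q^{2/13}\le y\le q$. Then $\chi$ takes each of the values $\pm1$ on at least $yq^{-o(1)}$ positive integers up to $y$. Here $o(1)\to0$ as $q\to\infty$, uniformly in $\chi$ and $y$.
\end{Lemma}

\begin{proof}
Put $\rho=\varphi(q)/q$ and $\Phi(z)=\#\{1\le n\le z:(n,q)=1\}$. For $z\ge1$ we have $\Phi(z)\ge1$ and $|\Phi(z)-\rho z|\le\tau(q)$, so $\Phi(z)\ge\rho z/(2\tau(q))$.

Let $1\le z\le q$. One of the two signs is taken by $\chi$ on at least $\Phi(\sqrt z)/2$ integers up to $\sqrt z$. Multiplying these integers in pairs and using the divisor bound, we get
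\begin{equation}\label{eq:plus}
\#\{n\le z:\chi(n)=1\}\ge zq^{-o(1)}\qquad\text{uniformly for }1\le z\le q.
\end{equation}
This settles the value $+1$.

For the value $-1$ we first need an upper bound for $\Phi$. Let $q_0$ be the product of the primes $p\mid q$ with $p\le\log q/\log\log q$. The remaining primes dividing $q$ have $\sum1/p=o(1)$. Indeed, this holds for those up to $\log q$ by Mertens' theorem, and $q$ has $o(\log q)$ prime factors in all. Hence $\varphi(q_0)/q_0=(1+o(1))\rho$. Put $Z=\tau(q_0)\log q$. Chebyshev's bound gives $\log Z\ll\log q/(\log\log q)^2$, and
\begin{equation}\label{eq:Phi}
\Phi(z)\le z\varphi(q_0)/q_0+\tau(q_0)\le(1+o(1))\rho z\qquad\text{for }z\ge Z.
\end{equation}

Let $x=q^{1/4+1/400}$, and let $\mathcal P$ be the set of primes $\ell$ with $\chi(\ell)=-1$. By Theorem \ref{burgess} and Lemma \ref{count}, there are $(1/2+o(1))\rho x$ integers $n\le x$ with $\chi(n)=-1$. Each is a prime of $\mathcal P$ times an integer coprime to $q$. Therefore
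$$(1/2+o(1))\rho x\le\sum_{\ell\in\mathcal P,\ \ell\le x}\Phi(x/\ell).$$
The primes $x/Z<\ell\le x$ contribute
$$\ll x\log Z/\log q\ll x/(\log\log q)^2=o(\rho x).$$
For the other primes we use \eqref{eq:Phi}, and conclude that $\sum_{\ell\in\mathcal P,\,\ell\le x}1/\ell\ge1/2-o(1)$. On the other hand,
$$\sum_{q^{2/13}<\ell\le x}\frac1\ell=\log(1.64125)+o(1),\qquad\log(1.64125)<0.496.$$
So $\sum_{\ell\in\mathcal P,\,\ell\le y}1/\ell\ge1/300$ for large $q$.

By \eqref{eq:plus}, there are thus at least $yq^{-o(1)}$ pairs $(\ell,m)$ with $\ell\in\mathcal P$, $\chi(m)=1$ and $\ell m\le y$. Each product satisfies $\chi(\ell m)=-1$ and arises from at most $\log_2q$ pairs.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{classical} and \ref{cosets}}\label{proofs}

\subsection{The exponent $2/3$}\label{pf main}
The following result is used in this subsection and in the last remark of \S\ref{further}, and nowhere else.

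\begin{Thm}[{\cite[Theorem 1.1]{O}}]\label{qrh}
No Dirichlet $L$-function has a zero in the half-plane $\operatorname{Re}s>7/8$.
\end{Thm}

Any fixed half-plane $\operatorname{Re}s>1-c$ would serve equally well. The next deduction is the usual one from GRH, with $7/8$ in place of $1/2$.

\begin{Prop}\label{nu qrh}
For all $q\ge1$ one has $\nu(q)\ll\big(\tau(q)\log^22q\big)^9$.
\end{Prop}

\begin{proof}
By Theorem \ref{qrh} and the functional equation, the nontrivial zeros of all primitive $L$-functions lie in the strip $1/8\le\operatorname{Re}s\le7/8$. The truncated explicit formula \cite[Chapter 19]{D}, taken at height $x$, then gives
$$\sum_{n\le x}\Lambda(n)\chi(n)\ll x^{7/8}\log^2(qx)\qquad(x\ge2)$$
for every nonprincipal $\chi$ modulo $q$. For the principal character and large $x$, the same sum is at least $x/2-O(\log^2(qx))$. By orthogonality, every $g\in G_q$ satisfies
$$\sum_{n\le x,\ n\in g}\Lambda(n)\ge\frac{x}{2|G_q|}-O\big(x^{7/8}\log^2(qx)\big).$$
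Take $x=A(\tau(q)\log^22q)^9$. Then $\log(qx)\ll\log2q+\log A$, so the right side is positive when $A$ is a large absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose coprime $a,q$ with $1\le q\le N^{4/3}$ and $|q\alpha-a|\le N^{-4/3}$. Apply Lemma \ref{mink} to $a/q$ with $M^2=qN^{2/3}$, so that $1<M\le N$. It gives $1\le n\le N$ with
$$\|\alpha n^2\|\le(\nu(q)+1)N^{-2/3}.$$
Since $\tau(q)\le\exp(O(\log N/\log\log N))$ for $q\le N^{4/3}$, the theorem follows from Proposition \ref{nu qrh}.
\end{proof}

\subsection{Prescribed Legendre symbols and the exponent $26/45$}\label{pf cosets}
Our aim is to show that if a single class contains no small integer, then essentially a whole coset of an index two subgroup contains none. Lemma \ref{signs} will rule that out.

We separate the primes dividing $q$ at $q^{1/13}$. Deleting any one large prime brings the modulus within the range of Burgess's theorem, and this lets us replace all the large primes by a single sign. The small primes are controlled by Lemma \ref{smooth} at a much shorter length. A triple product argument then produces the subgroup. Arguments of this last kind are familiar from work on products of primes in progressions; see for instance \cite{MT}.

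\begin{proof}[Proof of Theorem \ref{cosets}]
Let $m$ be the product of the odd primes dividing $q$. A unit modulo $8m$ which is a square modulo $8m$ is also a square modulo $q$. Hence $\nu(q)\le\nu(8m)$, and we may assume that $q=8m$ and that $q$ is large. Fix $0<\ve<1/10$ and put
$$W=q^{1/13},\qquad V=W^{1+\ve},\qquad R=V^3,\qquad\rho=\varphi(q)/q.$$
Suppose that some $g\in G_q$ contains no positive integer up to $R$. We shall derive a contradiction. Below, $n$ always denotes a positive integer coprime to $q$, and $\eta=\eta(\ve)>0$ is a constant small enough for \eqref{eq:small} and \eqref{eq:flip} to hold.

Let $L$ be the set of primes $p\mid q$ with $p>W$, so that $|L|\le12$. Put $q_1=q/\prod_{p\in L}p$. Then
$$G_q=G_{q_1}\times\{\pm1\}^L.$$
Write $s:G_q\to G_{q_1}$ for the projection, and $\lambda:G_q\to\{\pm1\}$ for the product of the coordinates indexed by $L$. Thus $\lambda(n)=\prod_{p\in L}\leg np$.

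\medskip
\emph{Step 1: the small primes.}
Lemma \ref{smooth} applies to the primitive character inducing any nonprincipal character of $G_{q_1}$. By Lemma \ref{count},
\begin{equation}\label{eq:small}
\#\{n\le V:s(n)=u\}=\frac{\rho V}{|G_{q_1}|}+O(Vq^{-\eta})\qquad\text{for all }u\in G_{q_1}.
\end{equation}
The main term is $Vq^{-o(1)}$, so every $u$ occurs. As $g$ does not occur, $L$ is not empty.

\medskip
\emph{Step 2: the large primes.}
For $h\in G_q$ let $F(h)$ be the number of $n\le R$ in the class $h$. For $p\in L$ let $e_p\in G_q$ be the element whose only nontrivial coordinate is the one at $p$.

The characters which are trivial on $e_p$ have conductor dividing $q/p$. This is less than $Q:=q^{12/13}$, and $R=Q^{(1+\ve)/4}$. So Theorem \ref{burgess} and Lemma \ref{count} give
\begin{equation}\label{eq:flip}
F(h)+F(he_p)=\frac{2\rho R}{|G_q|}+O(Rq^{-\eta})\qquad\text{for all }h\in G_q,\ p\in L.
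\end{equation}
Subtracting two such relations, we find that
$$F(he_pe_{p'})=F(h)+O(Rq^{-\eta})\qquad\text{for all }p,p'\in L.$$
The classes on which $s$ and $\lambda$ take the same values as on $g$ are the products of $g$ with an even number of the $e_p$. There are at most $2^{11}$ of them, and $F(g)=0$. Consider the homomorphism
$$\pi=(s,\lambda):G_q\to\overline G:=G_{q_1}\times\{\pm1\},$$
and write $\pi(g)=(u_0,\sigma)$. We have shown that
\begin{equation}\label{eq:rare}
\#\{n\le R:\pi(n)=(u_0,\sigma)\}\ll Rq^{-\eta}.
\end{equation}

\medskip
\emph{Step 3: constructing a character.}
For $i=1,2$ let $A_i$ be the set of elements of $\overline G$ which equal $\pi(n)$ for at least $V^iq^{-\eta/4}$ integers $n\le V^i$. We claim that
\begin{equation}\label{eq:miss}
(u_0,\sigma)\notin A_1A_1A_1\qquad\text{and}\qquad(u_0,\sigma)\notin A_1A_2.
\end{equation}
Otherwise we could multiply the corresponding integers. By the divisor bound, this would give at least $Rq^{-3\eta/4-o(1)}$ distinct $n\le R$ with $\pi(n)=(u_0,\sigma)$, contrary to \eqref{eq:rare}.

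By \eqref{eq:small}, for every $u\in G_{q_1}$ we can choose a sign $f(u)$ with $(u,f(u))\in A_1$. Every element of $G_{q_1}$ is its own inverse, so the first part of \eqref{eq:miss} forces
$$f(u)f(v)f(uvu_0)=-\sigma\qquad\text{for all }u,v\in G_{q_1}.$$
Comparing this with the same identity for the pair $(1,uv)$, we get
$$f(u)f(v)=f(1)f(uv).$$
In other words, $\psi:=f(1)f$ is a character of $G_{q_1}$. Define
$$\chi(n):=\lambda(n)\psi(s(n)).$$
This is a real character modulo $q$. It is nonprincipal, because $\chi(e_p)=-1$ for $p\in L$.

\medskip
\emph{Step 4: the contradiction.}
Let $(u,t)\in A_2$. Since $(uu_0,f(uu_0))\in A_1$, the second part of \eqref{eq:miss} gives $tf(uu_0)=-\sigma$. Equivalently,
$$t\psi(u)=\sigma',\qquad\text{where }\sigma':=-\sigma f(u_0)$$
does not depend on $(u,t)$. Hence every $n$ with $\chi(n)=-\sigma'$ has $\pi(n)\notin A_2$. By the definition of $A_2$,
$$\#\{n\le V^2:\chi(n)=-\sigma'\}\le|\overline G|\,V^2q^{-\eta/4}=V^2q^{-\eta/4+o(1)}.$$
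But $q^{2/13}\le V^2\le q$, so this contradicts Lemma \ref{signs} for large $q$.

We conclude that $\nu(q)\le R=q^{3(1+\ve)/13}$ for all large $q$ of the form $8m$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
By Theorem \ref{cosets} we may take $\kappa=3/13$ in Theorem \ref{transfer}, and $2/(3+6/13)=26/45$.
\end{proof}

\subsection{Further remarks}\label{further}
Any value $\kappa<1/(4\sqrt e)$ in Theorem \ref{transfer} would improve Burgess's bound for the least quadratic nonresidue. Without such an improvement, which Theorem \ref{qrh} does supply, that theorem cannot give an exponent above $4\sqrt e/(6\sqrt e+1)=0.605\ldots$.

The exponent $2/3$ is the limit of the lattice argument itself. If $\alpha$ is badly approximable, the hypothesis of Corollary \ref{dict} forces $d\gg\delta^{-2}$. The bound it provides for $n$ is then $\gg\delta^{-3/2}$, however small $\nu(d)$ may be. Heilbronn's conjecture therefore remains open, and further progress for all $\alpha$ needs another idea.

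For well approximable numbers the same argument gives more. Suppose that $\alpha$ is irrational and that $|\alpha-a/q|\le q^{-w}$ for infinitely many reduced fractions $a/q$, where $2\le w\le3$. Apply Corollary \ref{dict} with $\delta^2=4\nu(q)q^{1-w}$, together with Proposition \ref{nu qrh}. This gives $n\le q^{(w+1)/4+o(1)}$ with $\|\alpha n^2\|\le q^{-(w-1)/2+o(1)}$. So $\|\alpha n^2\|<n^{-\theta}$ has infinitely many solutions for every $\theta<2(w-1)/(w+1)$. This bound increases from $2/3$ at $w=2$ to $1$ at $w=3$.

\end{document}
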